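\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\lb}[3]{[{#1}\,{}_{#2}\,{#3}]}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title[Semi--infinite cohomology of nonlinear vertex algebras]{Semi--infinite cohomology of nonlinear vertex algebras and BRST operators for W--algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct semi--infinite cohomology for every vertex algebra $V$ that is freely generated by finitely many even fields of positive weight, however nonlinear its operator products are. To $V$ we attach a second freely generated vertex algebra $V^\sharp$ and a quantum BRST operator for $V\otimes V^\sharp$, with one pair of ghosts for each generator of $V$.

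This operator is universal. Up to gauge equivalence, the BRST operators that couple $V$ to a nonnegatively graded vertex algebra $M$ correspond bijectively to the homomorphisms $V^\sharp\to M$.

For W--algebras we prove that $W^k(\g,f)^\sharp\cong W^{-k-2h^\vee}(\g,f)$ for every simple Lie algebra $\g$, every nilpotent element $f$ and every level $k$. In particular, the BRST operators of critical and noncritical W--strings exist for all simple Lie algebras.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $V$ be a vertex algebra freely generated by fields $w_1,\ldots,w_r$, and let $m_1,\ldots,m_r$ be fields of the same weights in a second vertex algebra $M$. To impose the constraints $w_i=m_i$ one introduces a pair of ghosts $b_i,c^i$ for each of them and looks for an operator
\begin{equation}\label{Q}
Q=\oint\Big(\sum_i(w_i-m_i)c^i+\mbox{terms containing }b\Big)\quad\mbox{such that }Q^2=0.
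\end{equation}
If the operator products of the $w_i$ are linear, $Q$ is the differential of Feigin's complex of semi--infinite cohomology \cite{F,FGZ,V}. It exists when an anomaly cancels. For two Virasoro algebras the central charges must add up to $26$, and for two affine Lie algebras the levels must add up to $-2h^\vee$.

Arkhipov \cite{Ark} and Sevostyanov \cite{S} extended this theory to graded associative algebras $A$ with a triangular decomposition (see also \cite{Po}). There the anomaly is recorded by a second algebra $A^\sharp$, which acts on the semiregular bimodule of $A$. An augmentation of $A^\sharp$ is the datum needed in \cite{S} to perform quantum reduction with respect to $A$, that is, to define a semi--infinite Hecke algebra. In the concluding section of \cite{S} it is asked whether the assumptions on $A$ can be weakened.

The most important algebras for which these assumptions fail are the W--algebras. In a W--algebra the commutator of two positive modes of the generators contains normally ordered products, and hence negative modes as well. Classically, nonlinear constraints cause no difficulty, by the theorem of Batalin, Fradkin and Vilkovisky (see \cite{HT}). The existence of the quantum operator (\ref{Q}) is the basic problem of the theory of W--gravity and W--strings.

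Thierry-Mieg \cite{TM} found this operator for the algebra $W_3$ with central charge $100$, and a class of quadratic algebras was treated in \cite{SSN}. The operator coupling two copies of $W_3$ was found in \cite{BLNW}, and its cohomology is the subject of the book \cite{BMP}. The algebras $W_4$ and $WB_2$ were treated in \cite{Ho,Zh}. These results rest on explicit computation with operator products. A free field approach to $W_n$ through the superalgebra $\mathfrak{sl}(n|n-1)$ was proposed in \cite{BLNW2}. More recently Dhillon \cite{Dh} used Raskin's theorem \cite{R} to define a semi--infinite cohomology functor that pairs the derived categories of modules over principal W--algebras at levels $k$ and $-k-2h^\vee$. His construction is categorical and does not give an operator of the form (\ref{Q}). To our knowledge, the existence of such an operator has not been proved for the series $W_n$, and no general criterion was known.

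In this paper we solve the problem for all vertex algebras freely generated by finitely many even fields of positive weights $\Delta_1,\ldots,\Delta_r$. We construct a vertex algebra $V^\sharp$, freely generated by fields of the same weights, and an operator (\ref{Q}) with $M=V^\sharp$. Every BRST operator with nonnegatively graded $M$ is obtained from this one, up to gauge equivalence, by a unique homomorphism $V^\sharp\to M$ (Theorem \ref{main}). Thus $V^\sharp$ describes the anomaly exactly. In particular, $V$ has a BRST operator of its own if and only if $V^\sharp$ is augmented. If $V$ is conformal then so is $V^\sharp$, and the two central charges add up to $2\sum_i(6\Delta_i^2-6\Delta_i+1)$ (Theorem \ref{conf}).

We then compute $V^\sharp$ for the W--algebras of simple Lie algebras:
$$
W^k(\g,f)^\sharp\cong W^{-k-2h^\vee}(\g,f)
$$
for every nilpotent $f\in\g$ and every $k\in\C$ (Theorem \ref{wdual}). This gives the BRST operators of noncritical and critical W--strings in all types (Corollaries \ref{noncrit} and \ref{crit}).

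The method is as follows. We embed $V$ into a completed $\beta\gamma$--system, which plays the role of the semiregular bimodule, and define $V^\sharp$ as the commutant of $V$. The BRST operator is obtained by conjugating the chiral de Rham differential of \cite{MSV}. No operator product of $V$ has to be known.

The embedding is modelled on Weinstein's local symplectic realization of a Poisson manifold \cite{We}. Its existence comes down to the classical exactness of the variational complex (see \cite{DK2}). The idea that anomaly free couplings should be classified by homomorphisms from a universal algebra is familiar from Koszul duality in field theory \cite{CP}. For W--algebras we use the two--sided Drinfeld--Sokolov reduction of chiral differential operators on a group, which was introduced by I.~Frenkel and Styrkas \cite{FS} and by Arakawa \cite{A3}. Two technical proofs are given in the Appendix.

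\numberwithin{equation}{subsection}

\section{Semiregular bimodule}

In this section we construct the semiregular bimodule of a freely generated vertex algebra $V$ and define the algebra $V^\sharp$.

\subsection{Notation and recollections}\label{notation}

The ground field is $\C$. Every vertex superalgebra is graded by a weight $\Delta\in\frac12\Z$, and $a_{(n)}b$ has weight $\Delta(a)+\Delta(b)-n-1$. Negative weights are allowed. Homomorphisms preserve parity and all gradings. The equations that we solve are homogeneous, and we always choose homogeneous solutions and homogeneous lifts.

We write $\partial$ for the translation operator and $\lb a\lambda b=\sum_{n\ge0}\frac{\lambda^n}{n!}a_{(n)}b$. Recall (see \cite{K}) that $a_{(0)}$ is a derivation, that $(\partial a)_{(n)}=-na_{(n-1)}$, and that
\begin{gather*}
\lb b\lambda a=-(-1)^{|a||b|}\lb a{-\lambda-\partial}b,\\
\lb a\lambda{\lb b\mu c}-(-1)^{|a||b|}\lb b\mu{\lb a\lambda c}=\lb{\lb a\lambda b}{\lambda+\mu}c .
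\end{gather*}
In particular, $b_{(0)}a\equiv-(-1)^{|a||b|}a_{(0)}b$ modulo total derivatives.

We call a vertex algebra $V$ {\em freely generated} if it has even elements $w_1,\ldots,w_r$ of positive weights $\Delta_1,\ldots,\Delta_r$ such that the ordered monomials
$$
(\partial^{n_1}w_{i_1})_{(-1)}\cdots(\partial^{n_s}w_{i_s})_{(-1)}1,\qquad (i_1,n_1)\le\ldots\le(i_s,n_s),
$$
form a basis of $V$. Here pairs are ordered lexicographically. From now on $V$ is such an algebra.

Let $\D$ be the vertex algebra generated by even fields $\beta_i,\gamma^i$, and $\Lambda$ the vertex superalgebra generated by odd fields $b_i,c^i$, where $1\le i\le r$ and
$$
\lb{\beta_i}\lambda{\gamma^j}=\lb{b_i}\lambda{c^j}=\delta_{ij}.
$$
Fields denoted by the same letter commute. As spaces, $\D$ and $\Lambda$ are the free supercommutative algebras on these fields and their derivatives. The nonnegative modes of the fields act by multiples of partial derivatives. Let $P=\C[\partial^n\beta_i]\subset\D$. This commutative vertex algebra is the commutant of the $\beta_i$.

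We give $\beta_i,b_i$ the weight $\Delta_i$ and $\gamma^i,c^i$ the weight $1-\Delta_i$. The weights of $\Lambda$ are bounded below, and its weight spaces are finite--dimensional. We need a second grading, called the {\em order}. The fields $\beta_i,b_i$ have order $0$, the fields $\gamma^i,c^i$ have order $1$, and $\partial$ raises the order by one. Finally, $c^i$ and $b_i$ have {\em ghost numbers} $1$ and $-1$.

\subsection{Formal vertex algebras}

\begin{definition}
A formal vertex algebra is a $\C[t]$--supermodule $A$ without $t$--torsion, graded by weight and order, with a vacuum vector and $\C[t]$--bilinear products $a_{(n)}b$, such that:

(i) $t$ has weight $0$ and order $-1$, and the $n$-th product lowers both the sum of the weights and the sum of the orders by $n+1$;

(ii) every quotient $A/t^NA$ is a vertex superalgebra;

(iii) in each weight and order, $A$ is the inverse limit of these quotients.

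\noindent
The algebra $\ov A=A/tA$ is called the classical limit of $A$.
\end{definition}

We write $\ov a$ for the image of $a$ in $\ov A$. The vertex algebra identities hold in $A$ as $t$--adically convergent series. A homomorphism that is injective or bijective on classical limits is itself injective or bijective. Tensor products are taken over $\C[t]$ and completed. If $B$ is a vertex superalgebra graded by weight and order, $B[[t]]$ denotes the completion of $B[t]$ in the sense of (iii), and $A\otimes B$ means $A\otimes B[[t]]$.

Our main examples come from Li's filtration. For a vertex superalgebra $M$ let $F^pM$ be the span of the elements $a^1_{(-n_1-1)}\cdots a^s_{(-n_s-1)}1$ with $a^j\in M$, $n_j\ge0$ and $\sum n_j\ge p$.

\begin{proposition}{\bf (\cite{Li})}
The space $(F^pM)_{(n)}F^qM$ is contained in $F^{p+q-n-1}M$ for all $n$, and in $F^{p+q-n}M$ for $n\ge0$. The associated graded algebra is commutative and is generated by $M/F^1M$ as a differential algebra.
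\end{proposition}

The {\em Rees algebra} of $M$ is
$$
M_t=\bigoplus_{p\in\Z}t^{-p}F^pM,\quad\mbox{with the products }(a,b)\mapsto t^{n+1}a_{(n)}b .
$$
The $p$-th summand has order $p$. The classical limit $\ov M=M_t/tM_t$ is commutative, and $M_t/(t-1)M_t=M$. If the weights of $M$ are nonnegative, then $F^pM$ has no elements of weight less than $p$. In this case $M_t$ is a formal vertex algebra. Homomorphisms of Rees algebras are the same as homomorphisms of the original algebras.

\begin{lemma}\label{rees}
The map $\beta_i\mapsto\ov w_i$ is an isomorphism $P\to\ov V$. Conversely, let $A$ be a formal vertex algebra with $\ov A=P$. Then $A$ is the Rees algebra of $A/(t-1)A$, and the latter is freely generated by any lifts of the $\beta_i$.
\end{lemma}

\begin{proof}
The map $P\to\ov V$ is surjective, and the two algebras have the same character. Conversely, the weight spaces of $P$ are finite--dimensional, so the ordered monomials in the lifts form a basis of $A$ over $\C[t]$. The weights of $A$ are nonnegative, so $A$ is an ordinary vertex algebra. Its component of order zero generates $A$ and maps bijectively onto $A/(t-1)A$.
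\end{proof}

\subsection{Lifting of homomorphisms}

Let $B$ be a vertex superalgebra, and let $x=(x_1,\ldots,x_s)$ be even elements with $\lb{x_i}\lambda{x_j}\in\C\cdot1$. Denote their commutant by $B^x$. For $y\in B^s$ put
$$
(dy)_{ij}(\lambda)=\lb{x_i}\lambda{y_j}+\lb{y_i}\lambda{x_j}.
$$
A family $R_{ij}(\lambda)\in B[\lambda]$ is called a {\em cocycle} if $R_{ij}(\lambda)=-R_{ji}(-\lambda-\partial)$ and
\begin{equation}\label{cocycle}
\lb{x_k}\nu{R_{ij}(\lambda)}-\lb{x_i}\lambda{R_{kj}(\nu)}=\lb{R_{ki}(\nu)}{\lambda+\nu}{x_j}.
\end{equation}
We call the system $x$ {\em nondegenerate} if the operators $x_{i(n)}$, $n\ge0$, are locally nilpotent and there are even elements $x^j\in B$ with $\lb{x_i}\lambda{x^j}=\delta_{ij}$. For example, each of the systems $(\beta_i)$, $(\gamma^i)$ and $(\beta_i,\gamma^i)$ is nondegenerate in $\D$.

The next lemma is a form of the Poincar\'e lemma and of the exactness of the variational complex. It is proved in Appendix A1.

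\begin{lemma}\label{exact}
Let $x$ be a nondegenerate system.

(i) If $v_i(\lambda)\in B[\lambda]$ and $\lb{x_i}\lambda{v_j(\mu)}=\lb{x_j}\mu{v_i(\lambda)}$ for all $i,j$, then $v_i(\lambda)=\lb{x_i}\lambda a$ for some $a\in B$.

(ii) If $u_{(0)}x_i=0$ for all $i$, then $u\in B^x+\partial B$.

(iii) If $dy=0$, then $y_i=u_{(0)}x_i$ for some $u\in B$.

(iv) Every cocycle has the form $dy$.
\end{lemma}

Now let $A$ be any formal vertex algebra, and suppose that we are given a homomorphism $V_t/t^N\to A/t^N$, where $N\ge1$. Lift the images of the $w_i$ to elements $x_i\in A/t^{N+1}$. Let $\varphi:V_t/t^{N+1}\to A/t^{N+1}$ be the $\C[t]$--linear map that sends each ordered monomial in the $w_i$ to the same monomial in the $x_i$. Modulo $t^N$ it is the given homomorphism. Therefore the defect
\begin{equation}\label{defect}
\varphi(a)_{(n)}\varphi(b)-\varphi(a_{(n)}b)
\end{equation}
is divisible by $t^N$, and it vanishes if $a$ or $b$ is divisible by $t$. Define the {\em obstruction} $R_{ij}(\lambda)\in\ov A[\lambda]$ by
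$$
\lb{x_i}\lambda{x_j}-\varphi\big(\lb{w_i}\lambda{w_j}\big)=t^NR_{ij}(\lambda).
$$

\begin{lemma}\label{obstr}
The obstruction is a cocycle for the commuting system $\ov x$. Replacing $x_i$ by $x_i-t^Ny_i$ replaces $R$ by $R-dy$. If $R=0$, then $\varphi$ is a homomorphism.
\end{lemma}

\begin{proof}
The brackets $\lb{w_i}\lambda{w_j}$ are divisible by $t$. Hence $\varphi$ respects their derivatives and all products in which they occur. Apply $\varphi$ to the skew--symmetry and Jacobi identities for the $w_i$, and subtract the results from the same identities for the $x_i$. This gives the two cocycle conditions. For the same reason $\varphi(\lb{w_i}\lambda{w_j})$ does not depend on the lifts, which gives the second assertion.

Suppose that $R=0$. Let $\Gamma$ be the $\C[t]$--subalgebra of $V_t/t^{N+1}\times A/t^{N+1}$ generated by the elements $z_i=(w_i,x_i)$. The coefficients of $\lb{z_i}\lambda{z_j}$ lie in $t\Gamma$. So $\Gamma/t\Gamma$ is commutative and is spanned by the ordered monomials in the $z_i$. Since $t$ is nilpotent, these monomials span $\Gamma$ over $\C[t]$. Thus the graph of $\varphi$ is the subalgebra $\Gamma$.
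\end{proof}

An automorphism of $A$ is called {\em inner} if it is a convergent product of automorphisms $\exp(X_{(0)})$. Here the elements $X$ are even, have weight $1$ and order $1$, and tend to zero $t$--adically, and each $X_{(0)}$ is locally nilpotent on $\ov A$.

\begin{proposition}\label{lift}
Let $A$ be a formal vertex algebra. Let $x_1,\ldots,x_r\in\ov A$ be a nondegenerate system of commuting elements of weights $\Delta_i$ and order $0$.

(a) There is a homomorphism $\varphi:V_t\to A$ with $\ov{\varphi(w_i)}=x_i$.

(b) Any two such homomorphisms differ by an inner automorphism of $A$ that is the identity modulo $t$.

(c) The commutant $A^\varphi$ of $\varphi(V_t)$ is a formal vertex algebra with classical limit $\ov A^{\,x}$.

(d) If $u\in A$ and $u_{(0)}\varphi(V_t)=0$, then $u\in A^\varphi+\partial A$.
\end{proposition}

\begin{proof}
(a) The homomorphism exists modulo $t$ by Lemma \ref{rees}. It lifts from each power of $t$ to the next by Lemmas \ref{obstr} and \ref{exact}(iv).

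(b) Suppose that $\varphi'(w_i)-\varphi(w_i)=t^Ny_i$ with $N\ge1$. Both obstructions vanish, so $d\ov y=0$. Hence $\ov y_i=\ov u_{(0)}x_i$ for some $u\in A$. Then $\exp(t^Nu_{(0)})\varphi$ agrees with $\varphi'$ modulo $t^{N+1}$, and we iterate.

(c) The commutant is a closed subalgebra, and $ta\in A^\varphi$ implies $a\in A^\varphi$. So we only have to lift the elements of $\ov A^{\,x}$ to $A^\varphi$. Suppose that $\lb{\varphi(w_i)}\lambda a=t^Nv_i(\lambda)$ for all $i$. Then $a$ commutes with $\varphi(V_t)$ modulo $t^N$, and hence with $\varphi(\lb{w_i}\lambda{w_j})$ modulo $t^{N+1}$. By the Jacobi identity the $\ov v_i$ satisfy the hypothesis of Lemma \ref{exact}(i). Thus $\ov v_i(\lambda)=\lb{x_i}\lambda{\ov a'}$ for some $a'$. We replace $a$ by $a-t^Na'$ and iterate.

(d) By Lemma \ref{exact}(ii) and (c) we have $u=a+\partial v+tu'$ with $a\in A^\varphi$. The element $u'$ satisfies the same hypothesis as $u$, and we iterate.
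\end{proof}

\subsection{The semiregular bimodule and the algebra $V^\sharp$}

We apply Proposition \ref{lift} to the algebra $S=\D[[t]]$ and the system $(\beta_i)$. This gives an embedding $V_t\subset S$, unique up to an inner automorphism. The commutant of $V_t$ has classical limit $P$. By Lemma \ref{rees} it is the Rees algebra of a vertex algebra freely generated by fields $w_i^\sharp$ of weights $\Delta_i$, where $w_i^\sharp\equiv\beta_i$ modulo $t$.

\begin{definition}
This vertex algebra is denoted by $V^\sharp$. The algebra $S$ with its commuting subalgebras $V_t$ and $V^\sharp_t$ is called the semiregular bimodule of $V$.
\end{definition}

\begin{proposition}
$(V^\sharp)^\sharp\cong V$.
\end{proposition}

\begin{proof}
The Rees algebra of $(V^\sharp)^\sharp$ is the commutant of $V_t^\sharp$ in $S$. It contains $V_t$ and has the same classical limit.
\end{proof}

For example, let $V$ be the Heisenberg algebra with $\lb w\lambda w=\kappa\lambda$.  Then $w=\beta+\frac\kappa2t^2\partial\gamma$ and $w^\sharp=\beta-\frac\kappa2t^2\partial\gamma$. So $V^\sharp$ is the Heisenberg algebra of level $-\kappa$.

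\section{Semi--infinite cohomology}

In this section we construct the BRST operator for $V\otimes V^\sharp$, prove its universal property, and use it to define semi--infinite cohomology.

\subsection{BRST currents: definition and main theorem}

Let $M$ be a vertex superalgebra with nonnegative weights. We filter $V\otimes M\otimes\Lambda$ by the product of Li's filtrations on $V$ and $M$ and the order on $\Lambda$. Thus $F^p$ is spanned by the monomials in which the number of derivatives plus the number of ghosts $c$ is at least $p$. This filtration is finite in each weight. The specialization $t=1$ identifies $F^p$ with the component of order $p$ of $V_t\otimes M_t\otimes\Lambda$.

\begin{definition}
A BRST current for $V$ with coefficients in $M$ is an odd element $J\in V\otimes M\otimes\Lambda$ of weight $1$ and ghost number $1$ such that
$$
J\equiv\sum_i(w_i-m_i)c^i \mod F^2\quad\mbox{for some }m_i\in M,
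$$
and $J_{(0)}J$ is a total derivative.
\end{definition}

For such a current the operator $Q=J_{(0)}$ satisfies $Q^2=\frac12(J_{(0)}J)_{(0)}=0$ on every module. A term of ghost number one that contains $b$ contains at least two ghosts $c$. Hence the first condition holds for the integrand in (\ref{Q}).

A {\em gauge transformation} is an automorphism $\exp(X_{(0)})$, where $X\in F^2$ is even, of weight $1$ and ghost number $0$. Modulo total derivatives these elements $X$ form a nilpotent Lie algebra, so the gauge transformations form a group. Two BRST currents are called {\em equivalent} if they differ by a gauge transformation and a total derivative.

\begin{theorem}\label{main}
Let $V$ be a freely generated vertex algebra.

(a) For a suitable choice of the free generators $w_i^\sharp$ of $V^\sharp$ there is a BRST current
$$
J_V=\sum_i(w_i-w_i^\sharp)c^i+\mbox{terms containing }b\ \in\ V\otimes V^\sharp\otimes\Lambda .
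$$

(b) Let $M$ be a vertex superalgebra with nonnegative weights. Every BRST current for $V$ with coefficients in $M$ is equivalent to $(1\otimes\rho\otimes1)J_V$ for a unique homomorphism $\rho:V^\sharp\to M$.
\end{theorem}

Note that $J_V$ is a finite sum and contains no formal parameter.

\subsection{Construction of the universal current}\label{constr}

Here we prove Theorem \ref{main}(a). Put
$$
\B=S\otimes V^\sharp_t\otimes\Lambda .
$$
This algebra contains two copies of $V_t^\sharp$. We write $U$ for the middle tensor factor and $u_i$ for its generators. We write $\psi:U\to S\subset\B$ for the embedding onto the other copy. Comparing classical limits by Proposition \ref{lift}(c), we get
\begin{equation}\label{commutant}
\B^\psi=V_t\otimes U\otimes\Lambda .
\end{equation}

{\em Step 1. The chiral de Rham differential.} Let $J_0=\sum_i\beta_ic^i$ and $Q_0=(J_0)_{(0)}$. Then $Q_0J_0=0$. On the supercommutative algebra underlying $\D\otimes\Lambda$ the operator $Q_0$ is the odd derivation that commutes with $\partial$ and satisfies
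$$
Q_0\gamma^i=c^i,\qquad Q_0b_i=\beta_i,\qquad Q_0c^i=Q_0\beta_i=0 .
$$
Its cohomology is $\C$. The words ``closed'' and ``exact'' will refer to $Q_0$.

Consider the operator $\sum_{i,n}(\partial^nb_i)\,\partial/\partial(\partial^n\beta_i)$, and let $s$ be this operator divided by the total degree in $\beta$ and $b$. In degree zero we put $s=0$. Then $1-Q_0s-sQ_0$ is the substitution $\beta=b=0$. This substitution kills every element of negative ghost number. It sends a closed element of ghost number zero to a closed polynomial in the $\partial^n\gamma^i$, that is, to a constant. Consequently the operator $\pi=Q_0s$ has the following properties:

\smallskip
\noindent
$(*)$ {\em Its values are exact, and it is the identity on exact elements of ghost number $\le0$. It commutes with $\partial$ and with the operators $\beta_{i(n)}$, $n\ge0$.}
\smallskip

We extend these operators to $\B$ by letting them act trivially on $U$. The closed elements of ghost number zero in $\B$ form a subalgebra $U\oplus\mathcal E$, where $\mathcal E$ is its ideal of exact elements. An element $a\in\B$ is exact whenever $ta$ is exact.

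\smallskip
{\em Step 2. There is a homomorphism $\varphi:U\to U\oplus\mathcal E$ such that}
\begin{equation}\label{phi}
\varphi(a)-a\in\mathcal E\ \mbox{ for all }a\in U,\qquad \varphi(u_i)\equiv u_i+\beta_i\mod t .
\end{equation}
Modulo $t$ it exists, because the $\beta_i$ are exact and the elements $x_i=\ov u_i+\beta_i$ commute. Since $\ov u_i$ is central, $x_{i(n)}=\beta_{i(n)}$ for $n\ge0$. So the system $x$ is nondegenerate in $\ov\B$.

Suppose that $\varphi$ is constructed modulo $t^N$, and lift $\varphi(u_i)$ to an element of $u_i+\mathcal E$. Modulo the ideal $\mathcal E$ the resulting linear map is the identity of $U$. Hence the coefficients of the obstruction $R$ are exact. By Lemmas \ref{obstr} and \ref{exact}(iv) we have $R=dy$ in $\ov\B$. By $(*)$,
$$
R=\pi R=d(\pi y).
$$
Subtracting exact lifts of $t^N\pi y_i$, we obtain $\varphi$ modulo $t^{N+1}$.

\smallskip
{\em Step 3. Conjugation.} The derivation $(\sum_iu_i\gamma^i)_{(0)}$ acts on $\ov\B$ by $\beta_i\mapsto-\ov u_i$ and kills the other generators. So it is locally nilpotent there, and its exponential $\theta_0$ is an inner automorphism of $\B$. The homomorphisms $\theta_0\varphi$ and $\psi$ agree modulo $t$. By Proposition \ref{lift}(b), applied to $V^\sharp$, there is an inner automorphism $\theta$, equal to $\theta_0$ modulo $t$, with $\theta\varphi=\psi$.

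The operator $Q_0$ kills $\varphi(U)$. Therefore the zero mode of $\theta(J_0)$ kills $\psi(U)$. Moreover,
$$
\theta(J_0)=\sum_i(w_i-u_i)c^i+tJ'
$$
for some $J'\in\B$, and the first term lies in $\B^\psi$. Applying Proposition \ref{lift}(d) to $J'$ we find
$$
J\in\B^\psi,\qquad J\equiv\theta(J_0)\mod\partial\B,\qquad J\equiv\sum_i(w_i-u_i)c^i\mod t .
$$
Since $Q_0J_0=0$, we have $J_{(0)}J=\partial Z$ for some $Z\in\B$. Then
$$
0=\lb{\psi(u_i)}\lambda{\partial Z}=(\lambda+\partial)\lb{\psi(u_i)}\lambda Z .
$$
The last bracket is a polynomial in $\lambda$ modulo each power of $t$, so it vanishes. Thus $Z\in\B^\psi$. By (\ref{commutant}), $J$ specializes at $t=1$ to a BRST current with coefficients in $V^\sharp$.

\smallskip
{\em Step 4. Normal form.} Suppose that the part of $J$ without $b$ equals $\sum(w_i-u_i)c^i$ modulo $t^N$. Up to a total derivative, its next term is $t^N\sum\Phi_ic^i$ with $\Phi_i\in\ov V\otimes\ov U$. Write
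$$
\Phi_i=y_i+\sum_{j,n}\Phi_{ijn}\,\partial^n(\ov w_j-\ov u_j),\qquad y_i\in\ov U,
$$
and let $X\in\B^\psi$ be a lift of $\sum\Phi_{ijn}(\partial^nb_j)c^i$. Modulo $t^{N+1}$ and total derivatives, $\exp(t^NX_{(0)})$ adds $-t^NJ_{(0)}X$ to $J$. This cancels the terms with $\Phi_{ijn}$. The terms with $y_i$ are absorbed by taking $u_i-t^Ny_i$ as new generators. The process ends because the filtration is finite in weight one. This proves Theorem \ref{main}(a). \qed

The gauge transformations of Step 4 extend to $\B$ and fix $\psi(U)$. We include them in $\theta$, so that
\begin{equation}\label{theta}
\theta\varphi=\psi,\qquad \theta Q_0\theta^{-1}=(J_V)_{(0)} .
\end{equation}

\subsection{Classification of BRST currents}

Here we prove Theorem \ref{main}(b). We work in $A=V_t\otimes M_t\otimes\Lambda$, regard BRST currents as elements of order one, and write $\rho$ for $1\otimes\rho\otimes1$. The operator $\partial$ is injective on the elements of $\ov A$ of nonzero ghost number, as one sees from the terms of highest order in $\Lambda$. So in nonzero ghost number we may cancel powers of $t$ in congruences modulo total derivatives.

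Let $J$ be a BRST current. The operator $\ov Q=\ov J_{(0)}$ is the Koszul differential $b_i\mapsto\ov w_i-\ov m_i$, and $\ov V\otimes\ov M$ is the polynomial algebra over $\ov M$ in the variables $\partial^n(\ov w_i-\ov m_i)$. As in Step 1 above, there is an operator $\sigma$ commuting with $\partial$ such that
$$
\ov Q\sigma+\sigma\ov Q=1-\varepsilon,
$$
where $\varepsilon:\ov A\to\ov M[\partial^nc^i]$ is the substitution $b_i=0$, $\ov w_i=\ov m_i$. Hence $\varepsilon\ov Q=0$, and
\begin{equation}\label{koszul}
\ov QY\in\partial\ov A\quad\mbox{implies}\quad Y\equiv\varepsilon Y+\ov Q\sigma Y\mod\partial\ov A .
\end{equation}

{\em Existence of $\rho$.} Suppose that, after passing to an equivalent current, we have $J\equiv\rho(J_V)$ modulo $t^N$ for a homomorphism $\rho:V_t^\sharp/t^N\to M_t/t^N$. For $N=1$ this holds with $\rho(w_i^\sharp)=\ov m_i$, since $\ov M$ is commutative.

Lift $\rho$ to a linear map modulo $t^{N+1}$ as in Lemma \ref{obstr}, and let $R_{ij}(\lambda)=\sum_nR_{ijn}\lambda^n$ be the obstruction. Write $J=\rho(J_V)+t^NY$ with $Y\in\ov A$. We have $(J_V)_{(0)}J_V=\partial Z$, where $Z$ is divisible by $t$, and so $\rho(\partial Z)=\partial\rho(Z)$. The defect (\ref{defect}) depends only on classical limits, and $\ov J_V=\sum(\ov w_i-\ov{w_i^\sharp})c^i$. Since the $c^i$ have zero brackets, only nonnegative products of the $w_i^\sharp$ contribute to it. Therefore, modulo $t^{N+1}$ and total derivatives,
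$$
0\equiv J_{(0)}J\equiv t^N\Big(\sum_{i,j,n}R_{ijn}(\partial^nc^i)c^j+2\ov QY\Big).
$$
Applying $\varepsilon$, we see that $\sum R_{ijn}(\partial^nc^i)c^j$ is a total derivative. By skew--symmetry of $R$, its variational derivative with respect to $c^j$ is $-2\sum_{i,n}R_{ijn}\partial^nc^i$. Hence $R=0$, and $\rho$ is a homomorphism modulo $t^{N+1}$.

It follows that $\ov QY\in\partial\ov A$. By (\ref{koszul}), $Y\equiv\sum y_ic^i+\ov Q\,\ov X$ modulo $\partial\ov A$ for some $y_i\in\ov M$ and $X\in A$. The gauge transformation $\exp(t^NX_{(0)})$ removes the second term. The first is absorbed by replacing $\rho(w_i^\sharp)$ with $\rho(w_i^\sharp)-t^Ny_i$. The new map is again a homomorphism modulo $t^{N+1}$, because $dy=0$ in the commutative algebra $\ov M$. This completes the induction. Only finitely many of the gauge transformations are nontrivial.

\smallskip
{\em Uniqueness of $\rho$.} Let $J=\rho(J_V)$ and $Q=J_{(0)}$. Suppose that
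$$
\rho'(J_V)\equiv\exp(t^NX_{(0)})J\mod\partial A,\qquad N\ge1 .
$$
If $\rho'(w_i^\sharp)-\rho(w_i^\sharp)=t^ny_i$ with $n\le N$, we compare the terms with $t^n$ and apply $\varepsilon$. This shows that $\sum\ov y_ic^i$ is a total derivative, so that $\ov y_i=0$. Thus $\rho'\equiv\rho$ modulo $t^{N+1}$, and $\ov Q\,\ov X\in\partial\ov A$.

The element $\varepsilon\ov X\in\ov M$ has weight $1$ and order $N+1\ge2$, so it is zero. By (\ref{koszul}), $X\equiv QZ$ modulo $tA+\partial A$ for some $Z$. The gauge transformation $\exp(-t^N(QZ)_{(0)})$ fixes $J$ modulo $\partial A$, since $(QZ)_{(0)}J\equiv-Q^2Z=0$. Composing with it, we may replace $N$ by $N+1$. Hence $\rho'=\rho$. \qed

\subsection{Semi--infinite Tor functor and Hecke algebras}

Put $Q=(J_V)_{(0)}$. For a $V$--module $K$ and a $V^\sharp$--module $K'$ we define
$$
{\rm Tor}_V^{\frac\infty2+\bullet}(K,K')=H^\bullet(K\otimes K'\otimes\Lambda,Q).
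$$
The complex is an exact functor of each argument. If $V$ is an affine or a Virasoro vertex algebra, the usual BRST current is equivalent to $\rho(J_V)$ by Theorem \ref{main}(b), and $\rho$ is an isomorphism because it is one on classical limits. So in these cases we recover Feigin's complex.

An {\em augmentation} of $V^\sharp$ is a homomorphism $V^\sharp\to\C$. It is unique if it exists. Taking $M=\C$ in Theorem \ref{main} we obtain the following criterion.

\begin{corollary}\label{augm}
There is a BRST current $\sum_iw_ic^i+(\mbox{terms containing }b)$ in $V\otimes\Lambda$ if and only if $V^\sharp$ is augmented. Such a current is unique up to equivalence.
\end{corollary}

Suppose that $V^\sharp$ is augmented, and let $V\to A$ be a homomorphism of vertex algebras. Then $Q$ is a derivation of $A\otimes\Lambda$. Therefore
$$
{\rm Hk}^{\frac\infty2+\bullet}(A,V)=H^\bullet(A\otimes\Lambda,Q)
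$$
is a vertex superalgebra, and it acts on ${\rm Tor}_V^{\frac\infty2+\bullet}(K,\C)$ for every $A$--module $K$. This is the counterpart, for nonlinear constraints, of the semi--infinite Hecke algebra of \cite{S}.

As in the associative case, the semiregular bimodule is a unit for the Tor functor.

\begin{proposition}
Let $\rho:V^\sharp\to M$ be a homomorphism to a vertex superalgebra with nonnegative weights. The cohomology of $S\otimes M_t\otimes\Lambda$ with respect to $\rho(J_V)_{(0)}$ is concentrated in ghost number zero and is isomorphic to $M_t$. Under this isomorphism the inclusion $V_t^\sharp\subset S$ induces $\rho$.
\end{proposition}

\begin{proof}
Apply $\rho$ to the elements whose zero modes define $\theta$. This gives an inner automorphism $\theta_M$ of $S\otimes M_t\otimes\Lambda$ with $\theta_M\rho=\rho\theta$. By (\ref{theta}) it identifies our differential with $Q_0$, whose cohomology is $M_t$. It also identifies the inclusion of $V_t^\sharp$ with $\rho\varphi$. By (\ref{phi}), $\rho\varphi$ equals $\rho$ modulo exact elements.
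\end{proof}

\subsection{Conformal structure}

By a conformal vector we mean a Virasoro element $L$ such that $L_{(0)}=\partial$ and $L_{(1)}$ is the weight operator $H$. Put
$$
{\mathsf c}_*=2\sum_i(6\Delta_i^2-6\Delta_i+1).
$$
The algebras $\D$ and $\Lambda$ have standard quadratic conformal vectors $L^\D$ and $L^\Lambda$, for which their generators are primary. Their central charges are ${\mathsf c}_*$ and $-{\mathsf c}_*$.

\begin{theorem}\label{conf}
Suppose that $V$ has a conformal vector $L$ of central charge $\mathsf c$.

(a) $V^\sharp$ has a conformal vector $L^\sharp$ of central charge ${\mathsf c}_*-\mathsf c$.

(b) There are $G,Y\in V\otimes V^\sharp\otimes\Lambda$ with $QG=L+L^\sharp+L^\Lambda+\partial^2Y$. In particular, the total energy operator $(L+L^\sharp+L^\Lambda)_{(1)}$ acts by zero on ${\rm Tor}_V^{\frac\infty2+\bullet}(K,K')$.
\end{theorem}

\begin{proof}
(a) In $V_t$ we have $L_{(0)}=t^2\partial$, $L_{(1)}=t^2H$ and $L_{(3)}L=t^4{\mathsf c}/2$. So the zero mode of $t^2L^\D-L\in S$ kills $V_t$. By Proposition \ref{lift}(d), $t^2L^\D-L=L'+\partial X$ with $L'\in V_t^\sharp$. Comparing first modes, we see that $X_{(0)}$ also kills $V_t$. A second application of the proposition gives
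\begin{equation}\label{split}
t^2L^\D=L+L^\sharp+\partial^2Z,\qquad L^\sharp\in V_t^\sharp,\quad HZ=0 .
\end{equation}
Hence $L^\sharp_{(0)}=t^2\partial$ and $L^\sharp_{(1)}=t^2H$ on $V_t^\sharp$. For reasons of weight and order, $L^\sharp_{(3)}L^\sharp=t^4{\mathsf c}^\sharp/2$ is a scalar and the higher products vanish. Then $L^\sharp_{(2)}L^\sharp=0$ by skew--symmetry. So $L^\sharp$ is a conformal vector of $V^\sharp$.

Modulo $\partial S$ we have $a_{(n)}\partial b\equiv na_{(n-1)}b$. Therefore
$$
L^\D_{(3)}\partial^2Z\equiv(\partial^2Z)_{(3)}L^\D\equiv6HZ=0,\qquad(\partial^2Z)_{(3)}\partial^2Z\equiv0 .
$$
Now (\ref{split}) shows that the constant $t^4({\mathsf c}+{\mathsf c}^\sharp-{\mathsf c}_*)$ lies in $\partial S$. Hence it is zero.

(b) We use the notation of Section \ref{constr} and begin with a remark. Suppose that $a\in\B$ has ghost number $\le0$ and that all coefficients of the brackets $\lb{\varphi(u_i)}\lambda a$ are exact. Then $a$ is the sum of an element of $\B^\varphi$ and an exact element. Indeed, run the induction in the proof of Proposition \ref{lift}(c) starting from $N=0$. By $(*)$, each correction $a'$ may be replaced by $\pi a'$.

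Let $L^U\in U$ be the copy of $L^\sharp$. Put $\Omega=L^U+t^2(L^\D+L^\Lambda)$ and $T=L+L^U+t^2L^\Lambda\in\B^\psi$. By (\ref{split}), $\Omega-\psi(L^U)\equiv T$ modulo $\partial^2\B$. We have $\Omega_{(0)}=t^2\partial$ and $\Omega_{(1)}=t^2H$ on $\B$. So skew--symmetry gives $X_{(0)}\Omega\in\partial^2\B$ for every $X$ of weight one, and inner automorphisms fix $\Omega$ modulo $\partial^2\B$. Applying $\theta^{-1}$ we get
$$
\Omega-\varphi(L^U)=\theta^{-1}T+\partial^2Y_0,\qquad\mbox{where }\theta^{-1}T\in\B^\varphi .
$$
The left side is exact by (\ref{phi}), because $L^\D+L^\Lambda$ is closed and has no constant term. Thus $(\lambda+\partial)^2\lb{\varphi(u_i)}\lambda{Y_0}$ has exact coefficients, and so does $\lb{\varphi(u_i)}\lambda{Y_0}$. By the remark there is $Y_1\in\B^\varphi$ such that $\theta^{-1}T+\partial^2Y_1=Q_0G_1$ for some $G_1\in\B$.

The coefficients of $\lb{\varphi(u_i)}\lambda{G_1}$ are closed of ghost number $-1$, hence exact. By the remark again we may take $G_1\in\B^\varphi$. It remains to apply $\theta$ and put $t=1$. The last assertion follows from $(\partial^2Y)_{(1)}=0$.
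\end{proof}

\section{BRST operators for W--algebras}

In this section we compute $V^\sharp$ when $V$ is the W--algebra of a simple Lie algebra.

\subsection{Dual pairs}

For a smooth affine variety $\Sigma$ let $\C[J_\infty\Sigma]$ be the algebra of functions on its arc space. This is the differential algebra freely generated by $\C[\Sigma]$. Its order grading counts derivatives. If $I$ is a formal vertex algebra with $\ov I=\C[J_\infty\Sigma]$, then
$$
\{\ov a,\ov b\}=t^{-1}a_{(0)}b\mod t
$$
is a Poisson bracket on $\C[\Sigma]$. The following proposition allows one to recognize $V^\sharp$. It is proved in Appendix A2.

\begin{proposition}\label{pair}
Let $V$ and $V'$ be freely generated vertex algebras with generators $w_i$ and $w_i'$. Let $V_t\to I$ and $V'_t\to I$ be homomorphisms with commuting images, where $\ov I=\C[J_\infty\Sigma]$ and the Poisson variety $\Sigma$ is symplectic. Suppose that $\Sigma$ has a smooth closed Lagrangian subvariety $\Sigma_0$ whose ideal is graded by weight, and that the induced maps
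$$
\C[w_1,\ldots,w_r]\to\C[\Sigma_0]\leftarrow\C[w'_1,\ldots,w'_r]
$$
are isomorphisms. Then $V'\cong V^\sharp$.
\end{proposition}

\subsection{The algebra $W^k(\g,f)^\sharp$}

Let $\g$ be a simple Lie algebra with dual Coxeter number $h^\vee$, and let $G$ be the corresponding simply connected group. We identify $\g$ with $\g^*$ by the normalized invariant form. Let $(e,2x,f)$ be an $\mathfrak{sl}_2$--triple, and let $\g=\bigoplus\g_j$ be the eigenspace decomposition for ${\rm ad}\,x$. Put $\n=\g_{>0}$, and let $N\subset G$ be the unipotent group with Lie algebra $\n$. Let $\mathcal S_f=f+\g^e$ be the Slodowy slice. By \cite[Lemma 2.1]{GG} the adjoint action gives an isomorphism
\begin{equation}\label{slice}
N\times\mathcal S_f\to f+(\g_{\ge1})^\perp .
\end{equation}

We recall the Drinfeld--Sokolov reduction \cite{FF,KRW}. Let $V^k(\g)$ be the universal affine vertex algebra of level $k$. Let $\mathcal F_f$ be the product of the ghost system of $\n$ and the $\beta\gamma$--system of the symplectic space $\g_{1/2}$. For every homomorphism $V^k(\g)\to A$ the algebra $A\otimes\mathcal F_f$ carries a differential $d_f$, which is a derivation. It preserves the weight once the latter is shifted by $x$. We normalize signs so that the classical constraint is $f+(\g_{\ge1})^\perp$. By definition, $W^k(\g,f)=H^0(V^k(\g)\otimes\mathcal F_f,d_f)$.

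We need two known results.

\begin{proposition}{\bf (\cite{KW}, Theorem 4.1; \cite{DK1})}\label{kw}
For every $k\in\C$ the algebra $W^k(\g,f)$ is realized by a subalgebra of cocycles in $V^k(\g)\otimes\mathcal F_f$. It is freely generated, with $\dim(\g^f\cap\g_{-j})$ generators of weight $1+j$ for each $j\ge0$. The classical limits of the generators restrict to a system of coordinates on $\mathcal S_f$.
\end{proposition}

\begin{proposition}{\bf (\cite{GMS,AG}; see also \cite{A3})}
For every $k\in\C$ the vertex algebra $\D_{G,k}$ of chiral differential operators on $G$ receives homomorphisms from $V^k(\g)$ and $V^{-k-2h^\vee}(\g)$ with commuting images. Its classical limit is $\C[J_\infty T^*G]$, with the standard Poisson bracket on $T^*G$. The two homomorphisms reduce to the moment maps $\mu,\mu':T^*G\to\g^*$ of the two actions of $G$ on itself by translations.
\end{proposition}

Note that $\mu'=-\mu$ on the fibre $T_1^*G$ over the identity.

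\begin{theorem}\label{wdual}
For every simple Lie algebra $\g$, every nilpotent $f\in\g$ and every $k\in\C$,
$$
W^k(\g,f)^\sharp\cong W^{-k-2h^\vee}(\g,f).
$$
\end{theorem}

\begin{proof}
The triple $(-e,2x,-f)$ is conjugate to $(e,2x,f)$, so we may replace the right side by $W^{-k-2h^\vee}(\g,-f)$. Consider the complex
$$
C=\D_{G,k}\otimes\mathcal F_f\otimes\mathcal F_{-f},\qquad d=d_f+d_{-f},
$$
where $d_f$ uses the first affine algebra and $d_{-f}$ the second. The differential preserves Li's filtration, so it acts on $C_t$ and preserves the order.

We first compute the cohomology of $\ov C$ by the usual argument (compare \cite[Section 4]{A2}). The component of order zero is the classical BRST complex of the Hamiltonian action of $N\times N$ on the symplectic variety $T^*G\times\g_{1/2}\times\g_{1/2}$. The complex $\ov C$ is the differential superalgebra freely generated by this component. The zero fibre $Z$ of the moment map projects isomorphically onto the subvariety of $T^*G$ given by
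$$
\mu\in f+(\g_{\ge1})^\perp,\qquad\mu'\in-f+(\g_{\ge1})^\perp .
$$
By (\ref{slice}) we have $Z\cong N\times N\times\Sigma$, where
$$
\Sigma=\{y\in T^*G:\ \mu(y)\in\mathcal S_f,\ \mu'(y)\in-\mathcal S_f\}.
$$
Both coordinates in $\g_{1/2}$ vanish on $\Sigma$. The action on $Z$ is free, so the moment map is smooth along $Z$. The variety $\Sigma$ is smooth, and the reduced symplectic form on it is the restriction of the form of $T^*G$.

Now $\ov C$ is the total complex of a double complex, which is bounded in each order. One differential is the Koszul differential of the components of the moment map and their derivatives. By smoothness its cohomology is $\C[J_\infty Z]$, in degree zero. The other is the Chevalley differential of $(\n\oplus\n)[[z]]$. Since $\C[J_\infty Z]=\C[J_\infty(N\times N)]\otimes\C[J_\infty\Sigma]$ and $N$ is unipotent, we obtain
$$
H^0(\ov C)=\C[J_\infty\Sigma],\qquad H^i(\ov C)=0\ \mbox{ for }i\ne0 .
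$$
By induction on $m$, the cohomology of $C_t/t^m$ is concentrated in degree zero and is free over $\C[t]/t^m$, and the transition maps are surjective. Hence
$$
I=\varprojlim H^0(C_t/t^m),
$$
with the limit taken in each weight and order, is a formal vertex algebra with $\ov I=\C[J_\infty\Sigma]$. Its Poisson bracket on $\Sigma$ is that of the Hamiltonian reduction.

By Proposition \ref{kw} the two W--algebras are commuting subalgebras of cocycles in $C$. So their Rees algebras map to $I$ with commuting images. Put
$$
\Sigma_0=\Sigma\cap T_1^*G=\{y\in T_1^*G:\ \mu(y)\in\mathcal S_f\}.
$$
This subvariety is isotropic, and $\dim\Sigma=2\dim\mathcal S_f=2\dim\Sigma_0$. So it is Lagrangian. The weight grading comes from the dilation of the fibres of $T^*G$ combined with conjugation by a one--parameter subgroup of $G$. This action preserves $\Sigma$ and $T_1^*G$, hence also $\Sigma_0$. Finally, $\mu$ and $\mu'$ map $\Sigma_0$ isomorphically onto $\mathcal S_f$ and $\mathcal S_{-f}=-\mathcal S_f$. By the last assertion of Proposition \ref{kw}, the hypotheses of Proposition \ref{pair} are satisfied.
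\end{proof}

\subsection{Noncritical and critical W--strings}

Theorems \ref{main} and \ref{wdual} together give the following.

\begin{corollary}\label{noncrit}
For all $\g$, $f$ and $k$ there is a BRST current of the form (\ref{Q}) in
$$
W^k(\g,f)\otimes W^{-k-2h^\vee}(\g,f)\otimes\Lambda,
$$
in which the $m_i$ are free generators of the second factor. The algebra $W^k(\g,f)$ has a BRST current with coefficients in $\C$ if and only if the simple graded quotient of $W^{-k-2h^\vee}(\g,f)$ is $\C$.
\end{corollary}

Now let $f$ be principal, and write $W^k(\g)$ for $W^k(\g,f)$. The weights $\Delta_i$ are then the degrees of the basic invariants of $\g$, and $r$ is the rank. Let $h$ be the Coxeter number.

\begin{corollary}\label{crit}
Let $\g$ be any simple Lie algebra and $k+h^\vee=-h^\vee/(h+1)$. Then $W^k(\g)\otimes\Lambda$ contains a BRST current $\sum_iw_ic^i+(\mbox{terms containing }b)$, unique up to equivalence. The central charge of $W^k(\g)$ is ${\mathsf c}_*$.
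\end{corollary}

\begin{proof}
Put $u=h+1$, which is prime to $h^\vee$ and to the lacing number of $\g$. The level $k'=-k-2h^\vee=-h^\vee+h^\vee/u$ is a boundary admissible level. The reduction of the simple affine vertex algebra of this level is a quotient of $W^{k'}(\g)$ \cite{A2}, and it is known to be trivial. Indeed, by \cite{KW2} its character is
$$
\prod_{n\ge1}\frac{(1-q^{un})^r}{(1-q^n)^r}\prod_{\alpha>0}\big(1-q^{u(n-1)+{\rm ht}\,\alpha}\big)\big(1-q^{un-{\rm ht}\,\alpha}\big).
$$
For $1\le j\le h$ the numbers of positive roots of heights $j$ and $u-j$ add up to $r$, so this product equals $1$. Thus $W^{k'}(\g)$ is augmented, and Corollary \ref{augm} applies. The augmentation kills $L^\sharp$, so ${\mathsf c}={\mathsf c}_*$ by Theorem \ref{conf}(a).
\end{proof}

For $\g=\mathfrak{sl}_n$ we have ${\mathsf c}_*=2(n-1)(2n^2+2n+1)$. For $n=2,3,4$ this gives the values $26$, $100$ and $246$ known from \cite{FGZ,TM,Ho,Zh}.

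\section*{Open problems and concluding remarks}

The homotopies used in this paper are explicit. So $V^\sharp$ and $J_V$ can be computed from the operator products of $V$ in finitely many steps. We do not know a closed formula for $J_V$, even for the series $W_n$.

For principal W--algebras one expects our Tor functor to agree with the functor of \cite{Dh}. We have not proved this. It would also be interesting to compute the cohomology of Fock modules and of minimal models, and to extend the results of \cite{BMP} to all simple Lie algebras.

We have assumed that the generators of $V$ are even. Odd generators require bosonic ghosts, whose weights may be unbounded below. Our argument for the finiteness of $J_V$ then fails, and it is natural to ask when a finite current exists.

\section*{Appendix}

\subsection*{A1. Proof of Lemma \ref{exact}}

Write $D_i(\lambda)u=\lb{x_i}\lambda u=\sum_n\lambda^nD_{in}u$. The operators $D_{in}$ commute with each other. In an expression such as $D_i(-\lambda-\partial)u$ the derivative $\partial$ is applied after $D_{in}$, so that $\lb u\lambda{x_i}=-D_i(-\lambda-\partial)u$. For a polynomial $p(\nu)=\sum p_n\nu^n\in B[\nu]$ put
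$$
\Gamma^kp(\nu)=\sum_n(\partial^nx^k)_{(-1)}p_n\in B .
$$
The commutator formula gives
$$
D_i(\lambda)\Gamma^kp(\nu)=\delta_{ik}p(\lambda)+\Gamma^kD_i(\lambda)p(\nu),\qquad\partial\,\Gamma^kp(\nu)=\Gamma^k(\nu+\partial)p(\nu).
$$
Define $Eu=\sum_k\Gamma^kD_k(\nu)u$. Then $E$ commutes with $\partial$, and $D_{in}E=(E+1)D_{in}$.

Every $u\in B$ is killed by all products of $m+1$ operators $D_{in}$, for some $m$. By induction on $m$, the vector $(E-1)\cdots(E-m)u$ is then killed by all $D_{in}$, and hence by $E$. So $E$ is diagonalizable with nonnegative integer eigenvalues. As $D_{in}$ lowers the eigenvalue by one, $\ker E=B^x$. The hypotheses of (i)--(iv) pass to eigencomponents. We may therefore assume that the given elements have eigenvalue $m$.

(i) Put $a=\sum_k\Gamma^kv_k(\nu)$. Then
$$
D_i(\lambda)a=v_i(\lambda)+\sum_k\Gamma^kD_k(\nu)v_i(\lambda)=(m+1)v_i(\lambda).
$$

(ii) We have $D_k(-\partial)u=0$. So $D_k(\nu)u=(\nu+\partial)p_k(\nu)$ for some $p_k$, and $mu=\partial\sum_k\Gamma^kp_k(\nu)$.

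(iii) The hypothesis says that $D_k(\nu)y_i=D_i(-\nu-\partial)y_k$. For $u=\sum_k\Gamma^ky_k$ we get
$$
-u_{(0)}x_i=D_i(-\partial)u=y_i+\sum_k\Gamma^kD_i(-\nu-\partial)y_k=(m+1)y_i .
$$

(iv) Put $y_j=\sum_k\Gamma^kR_{kj}(\nu)$. Using the skew--symmetry of $R$ we get
\begin{align*}
\lb{x_i}\lambda{y_j}&=R_{ij}(\lambda)+\sum_k\Gamma^k\lb{x_i}\lambda{R_{kj}(\nu)},\\
\lb{y_i}\lambda{x_j}&=R_{ij}(\lambda)+\sum_k\Gamma^k\lb{R_{ki}(\nu)}{\lambda+\nu}{x_j}.
\end{align*}
By (\ref{cocycle}) the sum of these expressions is $(m+2)R_{ij}(\lambda)$. \qed

\subsection*{A2. Proof of Proposition \ref{pair}}

We divide the equations of $\Sigma_0$ by $t$ and show that the resulting algebra is the semiregular bimodule. In this proof a numerical subscript on an algebra denotes the order.

\smallskip
{\em Step 1. The algebra $I'$.} The algebra $\ov I$ has no components of negative order. Hence every element of $I[t^{-1}]$ of order $-m\le0$ lies in $t^mI$. Let $\mathfrak i\subset\C[\Sigma]$ be the ideal of $\Sigma_0$, let $K\subset I_0$ be its preimage, and put $\X=t^{-1}K$. The elements of $\X$ have order one, and $I_1\subset\X$. Since $\ov I$ is commutative and $\{\mathfrak i,\mathfrak i\}\subset\mathfrak i$, we have for $n\ge0$
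$$
\X_{(n)}I\subset I,\qquad I_{(n)}\X\subset I,\qquad\X_{(0)}\X\subset\X,\qquad\X_{(n+1)}\X\subset I .
$$
Let $I'\subset I[t^{-1}]$ be the span of the elements
$$
\xi^1_{(n_1)}\cdots\xi^s_{(n_s)}a,\qquad s\ge0,\quad\xi^j\in\X,\quad n_j<0,\quad a\in I .
$$
By the inclusions above, the commutator formula and induction on $s$, the space $I'$ is stable under all modes of $I$, and then under all modes of $\X$. The formula for the modes of $\xi_{(n)}v$ and another induction on $s$ show that $I'$ is closed under all products. The infinite sums in these formulas converge $t$--adically, so their tails lie in $t^NI\subset t^NI'$ for any given $N$. Also, $u_{(n)}v\in t^NI$ for large $n$, by order. Thus each $I'/t^NI'$ is a vertex algebra, and the completion $\widehat I$ of $I'$ is a formal vertex algebra. Put $B=I'/tI'$.

\smallskip
{\em Step 2. The components of low order.} We have $I'_p=I_p$ for $p\le0$, so $B$ has no components of negative order. We claim that $I'_1=\X$. A spanning element of order one with $s\ge1$ has the form $\xi_{(n)}v$, where $n<0$ and $v$ has order $n+1$. Hence $v\in I$, and $v\in tI$ unless $n=-1$. In both cases $(t\xi)_{(n)}v\in K$. This proves the claim. Consequently
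$$
B_0=I_0/K=\C[\Sigma_0]=\C[\beta_1,\ldots,\beta_r],
$$
where $\beta_i$ now denotes the image of $w_i$. The image of $I$ in $B$ is the commutative subalgebra generated by the $\beta_i$.

Since $\Sigma_0$ is Lagrangian, the Poisson bracket identifies $\mathfrak i/\mathfrak i^2$ with the module of vector fields on $\Sigma_0$. So there are $\gamma^j\in\X$ such that the classes of the $t\gamma^j$ form a basis of $\mathfrak i/\mathfrak i^2$ and $\lb{\beta_i}\lambda{\gamma^j}=\delta_{ij}$ in $B$. Then
$$
\X=I_1+\sum_j(I_0)_{(-1)}\gamma^j+t\,\X_{(-1)}\X .
$$
Therefore $B$ is generated by the $\beta_i$ and the $\gamma^j$. Moreover, $B_1$ is spanned by the elements $g_{(-1)}\partial\beta_j$ and $g_{(-1)}\gamma^j$ with $g\in B_0$.

\smallskip
{\em Step 3. $B$ is isomorphic to $\D$.} The nonnegative modes of the $\gamma^j$ act on differential polynomials in the $\beta_i$ by the same partial derivatives as in $\D$. The kernel of $P\to B$ is stable under these derivatives and does not contain $1$, so $P\subset B$.

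Put $R_{ij}(\lambda)=\lb{\gamma^i}\lambda{\gamma^j}$. Its coefficients lie in $B_0$ and $B_1$ and are killed by the derivations $\beta_{k(0)}$. By Step 2 they lie in $P$. Skew--symmetry and the Jacobi identity in $B$ say that $R$, regarded as a family in $\D[\lambda]$, is a cocycle for the nondegenerate system $(\gamma^i)$ of $\D$. The dual elements for this system are the $-\beta_i$. So the formula in Appendix A1 gives $R=dy$ with $y_i\in P$. The elements $\gamma^i-y_i\in B$ commute with each other. Together with the $\beta_i$ they define a surjective homomorphism $\D\to B$. It is injective because $\D$ is simple.

\smallskip
{\em Step 4. $\widehat I$ is isomorphic to $S$.} Let $x_a$ run over the $2r$ generators of $\D=B$, and let $\omega_{ab}=\lb{x_a}\lambda{x_b}\in\C$. Suppose that we have lifts $\widehat x_a\in\widehat I$ with $\lb{\widehat x_a}\lambda{\widehat x_b}=\omega_{ab}+t^NR_{ab}(\lambda)$, where $N\ge1$. Then $\ov R$ is a cocycle for the nondegenerate system $(x_a)$. By Lemma \ref{exact}(iv) we can correct the lifts by multiples of $t^N$ so as to replace $N$ by $N+1$. In the limit we obtain a homomorphism $S\to\widehat I$. It is bijective on classical limits, and hence bijective.

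\smallskip
The homomorphism $V_t\to\widehat I=S$ sends $w_i$ to $\beta_i$ modulo $t$. By Proposition \ref{lift}(b), the commutant of its image is isomorphic to $V_t^\sharp$. The algebra $V'_t$ maps to this commutant. On classical limits this is the map of free differential algebras induced by the isomorphism $\C[w'_1,\ldots,w'_r]\to\C[\Sigma_0]$. Hence $V'_t\cong V_t^\sharp$, and putting $t=1$ we obtain $V'\cong V^\sharp$. \qed

\end{document}
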